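\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tb}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\de{\delta}
\def\ga{\gamma}
\def\ka{\kappa}
\def\om{\omega}
\def\pp{\partial}
\def\fy{\varphi}

\begin{document}

\title[Stable Blowup for the Inviscid Primitive Equations]
{Finite-time Blowup for Open Sets of Analytic Data in the Inviscid Primitive Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao, Ibrahim, Nakanishi and Titi, and independently Wong, proved that solutions of the inviscid primitive equations can break down in finite time. Their data, like those of the later blowup results, have a horizontal velocity that is constant on a vertical line, a condition of infinite codimension. We prove that blowup occurs for open sets of analytic data. We work in a periodic channel, with flows that are independent of one horizontal variable. No other symmetry is imposed, the rotation rate is arbitrary, and the temperature may be perturbed along with the velocity. Our open sets come arbitrarily close, in every $C^m$ norm, to every smooth datum with zero temperature whose velocity profile on some vertical line is constant or linearly unstable. The whole solution is controlled up to the blowup time $t_*$. Its gradient stays bounded away from one vertical line, while $u_x$ and the vertical velocity grow exactly like $(t_*-t)^{-1/2}$. We first reduce the equations to a one-dimensional quasilinear system in a Banach space, and then show that the collision of two complex square-root singularities is stable for that system.
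\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

Without viscosity and heat diffusion, the primitive equations of the ocean and the atmosphere read
\begin{equation}\label{PE}
\begin{aligned}
&u_t+uu_x+vu_y+wu_z+p_x-Rv=0,\\
&v_t+uv_x+vv_y+wv_z+p_y+Ru=0,\\
&p_z+T=0,\\
&T_t+uT_x+vT_y+wT_z=0,\\
&u_x+v_y+w_z=0.
\end{aligned}
\end{equation}
We pose them in the channel $0\le z\le H$, with $w=0$ at the top and the bottom, and with period $L$ in the horizontal variables. The viscous system is globally well posed \cite{CT}. System \eqref{PE} is locally well posed for analytic data \cite{KTVZ}. Its two-dimensional homogeneous version, the hydrostatic Euler equations, is also locally well posed for convex velocity profiles \cite{Br,MW}. It is ill posed in Sobolev spaces near shear flows $U(z)$ for which
\begin{equation}\label{unst}
\int_0^H\frac{dz}{(U(z)-c)^2}=0\quad\text{for some }c\in\C\setminus\R,
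\end{equation}
see \cite{Re,HN}. We call a continuous real profile \emph{unstable} if it satisfies \eqref{unst}.

Cao, Ibrahim, Nakanishi and Titi \cite{CINT} proved finite-time breakdown for certain $y$-independent data with $u$ odd in $x$, using a closed equation on the line $x=0$. Wong \cite{Wo} needs no parity, but assumes that $u_0$ is constant on a vertical line. Rotation was included in \cite{ILT} and temperature in \cite{ILQT}. Collot, Ibrahim and Lin \cite{CIL} found a blowup at the rate $(t_*-t)^{-1}$ that is stable for the equation on the symmetry line. Recently Collot, Ibrahim and Qian \cite{CIQ} extended the corresponding odd solution to a strip of width $(t_*-t)^{3/2}$ around that line. As they point out, the full solution might become singular elsewhere at an earlier time. For a class of convex data, Ca\~nulef-Aguilar \cite{CA} showed that either smoothness or convexity is lost. To our knowledge, every proof of actual blowup uses a vertical line on which $u_0$ is constant. An arbitrarily small perturbation destroys this property, and it is natural to ask whether blowup can survive all small perturbations.

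We show that it can, for analytic $y$-independent perturbations of $(u,v,T)$ and for every $R$. Take a smooth $y$-independent datum with zero temperature such that, on some vertical line, $u$ is constant or unstable. Theorem \ref{main} states that each of its $C^m$ neighborhoods contains a nonempty open set of analytic data that blow up, in as short a time as we wish. The solutions exist in the whole channel until the blowup time $t_*$, and both $\|u_x\|_{L^\infty}$ and $\|w\|_{L^\infty}$ are comparable to $(t_*-t)^{-1/2}$. For the two-dimensional system of \cite{CINT}, Theorem \ref{smooth} gives an open set of analytic data, strictly increasing in $z$, for which every $C^2$ solution blows up.

The singularity arises when two complex branch points meet on the real axis. This picture goes back to Moore's work on vortex sheets \cite{Mo}; see also \cite{CO}. For systems with two characteristic speeds, Caflisch, Ercolani, Hou and Landis \cite{CEHL} showed by a hodograph method that such collisions are generic; see also the elliptic umbilic catastrophe in \cite{DGK}. The primitive equations have, in addition, a continuum of real speeds, and we replace the hodograph method by estimates on a moving complex domain.

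In section \ref{S-2} we rewrite the equations as a quasilinear system in a Banach space and compute its nonreal speeds. In section \ref{S-3} we prove stable blowup for a general class of such systems. In section \ref{S-4} we return to the primitive equations and prove the two theorems.

\section{Derivation of a reduced system}\label{S-2}

By scaling we take $L=2\pi$ and $H=1$. We write $\Tb=\R/2\pi\mathbb Z$, and $\av f$ for the integral of $f$ over $[0,1]$ in the vertical variable. Solutions of \eqref{PE} that do not depend on $y$ satisfy, in $\Tb\times[0,1]$,
\begin{equation}\label{PE2}
\begin{gathered}
u_t+uu_x+wu_z+p_x=Rv,\qquad v_t+uv_x+wv_z=-Ru,\\
T_t+uT_x+wT_z=0,\qquad p_z=-T,\qquad u_x+w_z=0,\qquad w|_{z=0,1}=0 .
\end{gathered}
\end{equation}
A \emph{datum} is a real triple $(u_0,v_0,T_0)$ on $\Tb\times[0,1]$ such that $\av{u_0}$ is independent of $x$, as the boundary condition requires. Let $O_r=\{z\in\C:\operatorname{dist}(z,[0,1])<r\}$. We denote by $\mathcal A_\sigma$ the Banach space of data that have a bounded holomorphic extension to $\{|\im x|<\sigma\}\times O_\sigma$, with the supremum norm.

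Averaging the first equation in $z$ and using periodicity determines $p_x$ from $(u,v,T)$. Hence a datum determines all time derivatives at $t=0$, and a real-analytic solution is unique, up to a function of $t$ in the pressure. If $\alpha_1'=R\alpha_2$ and $\alpha_2'=-R\alpha_1$, then \eqref{PE2} is invariant under
\begin{equation}\label{gal}
x\mapsto x+\int_0^t\alpha_1\,ds,\qquad (u,v)\mapsto(u+\alpha_1(t),v+\alpha_2(t)).
\end{equation}
We may therefore subtract from $u_0$ and $v_0$ their means over $\Tb\times[0,1]$.

We use semi-Lagrangian variables, as in \cite{Za,Br}. The fluid is foliated by material curves $z=Z(t,x,a)$, $0\le a\le 1$. We put $\eta=Z_a$ and let $\hat u,\hat v,\hat T$ be the values of $u,v,T$ on these curves. The reduced system is
\begin{equation}\label{SL}
\begin{aligned}
&\eta_t+(\eta\hat u)_x=0,&&\hat u_t+\hat u\hat u_x+N+P=R\hat v,\\
&\hat v_t+\hat u\hat v_x=-R\hat u,\qquad&&\hat T_t+\hat u\hat T_x=0,
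\end{aligned}
\end{equation}
where
\[
N=\hat T\int_0^a\eta_x\,da'-\int_0^a(\eta\hat T)_x\,da',\qquad
P=R\av{\eta\hat v}-\av{(\eta\hat u^2)_x+\eta N}.
\]

\begin{lemma}\label{back}
Consider a real-analytic periodic solution of \eqref{SL} with $\eta>0$. Assume that $\av\eta=1$, $\av{\eta\hat u}=0$ and $\int_\Tb\av{\eta\hat v}\,dx=0$ at $t=0$. Put $Z=\int_0^a\eta\,da'$. Then the formulas $(u,v,T)(t,x,Z)=(\hat u,\hat v,\hat T)$ and
\begin{equation}\label{w}
w(t,x,Z)=Z_t+\hat uZ_x=\int_0^a\big[(\hat u(a)-\hat u(a'))\eta_x(a')-\eta(a')\hat u_x(a')\big]\,da'
\end{equation}
define a real-analytic solution of \eqref{PE2}.
\end{lemma}

\begin{proof}
We have $\av\eta_t=-\av{\eta\hat u}_x$ and $\av{\eta\hat u}_t=(1-\av\eta)P$. By analyticity the first two constraints persist. So does the third, because $\av{\eta\hat v}_t+\av{\eta\hat u\hat v}_x=-R\av{\eta\hat u}$. Thus $Z(t,x,\cdot)$ is a diffeomorphism of $[0,1]$, and $w$ vanishes on the boundary. By the chain rule, $\eta(u_x+w_z)=\eta_t+(\eta\hat u)_x=0$, the material derivative becomes $\pp_t+\hat u\pp_x$, and $N=-\int_0^ZT_x\,dz$. The last identity and the third constraint give $\int_\Tb P\,dx=0$. Hence $p=\int_0^xP\,dx'-\int_0^zT\,dz'$ is periodic, and \eqref{PE2} holds.
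\end{proof}

Let $X$ be the space of bounded holomorphic maps $O_r\to\C^4$, with the conjugation $f^*(a)=\overline{f(\bar a)}$. For $\mathbf V=(\eta,\hat u,\hat v,\hat T)\in X$, system \eqref{SL} has the form
\begin{equation}\label{SLX}
\mathbf V_t+\mathbf A(\mathbf V)\mathbf V_x=\mathbf B(\mathbf V).
\end{equation}
No derivative in $a$ occurs, so $\mathbf A:X\to\mathcal L(X)$ and $\mathbf B:X\to X$ are continuous polynomials.

For a real-analytic profile $U$, let $I_k(\la)=\av{(U-\la)^{-k}}$. Since $I_2\sim\la^{-2}$ at infinity, $I_2$ has finitely many zeros in each half-plane $\im\la\ge\mathrm{const}>0$. We call an unstable profile \emph{nondegenerate} if exactly one zero $c$ of $I_2$ has maximal imaginary part, and $I_3(c)I_4(c)\ne0$.

\begin{lemma}\label{spec}
Let $\mathbf V=(\eta,\hat u,\hat v,0)\in X$. In the region $|\im\la|>\sup_{O_r}|\im\hat u|$, the spectrum of $\mathbf A(\mathbf V)$ consists of the zeros of
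\[
\Delta(\la)=1-\av\eta+\la^2\av{\eta(\hat u-\la)^{-2}}.
\]
A simple zero $c$ is an algebraically simple eigenvalue, with eigenvector
\begin{equation}\label{evec}
\big(\eta(\hat u-c)^{-2},\,-(\hat u-c)^{-1},\,0,\,0\big).
\end{equation}
When $\eta=1$ and $\hat u=U$, the derivative of this eigenvalue in the direction \eqref{evec} is $-3I_4(c)/(2I_3(c))$.
\end{lemma}

\begin{proof}
The operator $\mathbf A(\mathbf V)$ is the sum of a triangular operator, whose diagonal entries are multiplication by $\hat u$, and the rank-one operator
\[
(\dot\eta,\dot u,\dot v,\dot T)\mapsto-\av{\hat u^2\dot\eta+2\eta\hat u\dot u}\,(0,1,0,0).
\]
The triangular operator minus $\la$ maps $(-\eta(\hat u-\la)^{-2},(\hat u-\la)^{-1},0,0)$ to $(0,1,0,0)$. So the perturbation determinant is $\Delta$, and the first two claims follow from the Weinstein--Aronszajn formula \cite[IV.6]{Ka}. At $\eta=1$, $\hat u=U$ we have $\Delta'(c)=2c^2I_3(c)$, and the derivative of $\Delta(c)$ in the direction \eqref{evec} is $3c^2I_4(c)$.
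\end{proof}

\begin{lemma}\label{generic}
(i) The increasing profile $U_*$ defined by $U_*^3+U_*=4z-2$ is unstable and nondegenerate.

(ii) If $U$ is real-analytic and unstable, there are real polynomials $Q(z)$, arbitrarily small in any given $C^m$ norm, such that $U+Q$ is unstable and nondegenerate.
\end{lemma}

\begin{proof}
(i) We substitute $s=U_*(z)$, $dz=\frac14(3s^2+1)\,ds$, and integrate by parts to get
\[
(1-\la^2)I_2(\la)=3\int_0^1\frac{s^2(1-s^2)}{s^2-\la^2}\,ds-1,\qquad I_4(\la)=\frac{\la^2+5/3}{(\la^2-1)^3}.
\]
At a nonreal zero of $I_2$, the imaginary part of the first formula forces $\la^2\in\R$, so $\la=\pm i\tau$ with $\tau>0$. The right side of that formula has a negative derivative in $\tau$. It equals $1$ at $\tau=0$ and is negative at $\tau=1$. So there is exactly one zero in the upper half-plane, it is simple, and $I_4$ does not vanish there.

(ii) Let $c_1,\dots,c_n$ be the zeros with maximal imaginary part. The derivative of $I_k(c_j)$ in the direction $Q$ is $-k\av{Q(U-c_j)^{-k-1}}$. Since $U$ is not constant, the functions $(U-c_j)^{-k-1}$ and their conjugates are linearly independent. Hence $Q\mapsto(I_k(c_j))_{j\le n,\,2\le k\le4}\in\C^{3n}$ is a submersion at $0$ on some finite-dimensional space $\mathcal P$ of real polynomials.

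Near each $(0,c_j)$, the sets $\{I_2=I_3=0\}$ and $\{I_2=I_4=0\}$ therefore have real codimension four in $\mathcal P\times\C$, and their projections to $\mathcal P$ are null. After adding a small $Q$ outside these projections, we may assume that $I_3I_4\neq0$ at all the highest zeros. These zeros are then simple. By the submersion property for the new profile, a second small perturbation raises one of them and leaves the others fixed to first order.
\end{proof}

\section{Stable blowup of the reduced system}\label{S-3}

In this section $X$ is any complex Banach space with a conjugation, and $|\cdot|$ is its norm. A map is called \emph{real} if it commutes with conjugation. We study
\begin{equation}\label{sys}
V_t+A(t,x,V)V_x=B(t,x,V)
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A1)] The maps $A\in\mathcal L(X)$ and $B\in X$ are real, $2\pi$-periodic in $x$, and holomorphic and bounded for $|t|,|\im x|,|V|<r_0$. Moreover $B(t,x,0)=0$.
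\item[(A2)] The numbers $\pm i$ are isolated, algebraically simple eigenvalues of $A(0,0,0)$. The rest of the spectrum lies in $|\im\la|<1$.
\item[(A3)] Let $c(t,x,V)$ be the eigenvalue near $i$. There is an eigenvector $e$ of $A(0,0,0)$ for $i$ with $D_Vc(0,0,0)e=1$.
\end{itemize}
We fix $M\ge2$ and $\mu\in(0,1/2)$ so that the rest of the spectrum lies in the interior of
\[
\Lambda=\{|\re\la|\le M,\ |\im\la|\le1-2\mu\}.
\]

The model is the equation $V_t+(i+V)V_x=0$. Along its characteristics, $q=-1/V_x$ decreases at unit rate and $qq_x$ is conserved. When $qq_x$ is constant, $V$ has a square-root branch point, which moves upward if $V$ is small. We shall follow such a point and its mirror image by the two vertices of a moving domain.

\subsection*{Equations for the gradient}
We split $V_x$ into characteristic components, as John \cite{Jo} did for hyperbolic systems. Near $(t,x,V)=0$, let $\Pi_+,\Pi_-,\Pi_0$ be the spectral projections of $A$ for the spectrum near $i$, near $-i$, and in $\Lambda$. The operator $S=\sum_j\Pi_j(0)\Pi_j(t,x,V)$ is real, equals the identity at $0$, and satisfies $S\Pi_j=\Pi_j(0)S$. So $SAS^{-1}$ is block diagonal. We call $A_0(t,x,V)$ its block on $\Pi_0(0)X$, and write
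\[
Y=SV_x=Y_+e+Y_-e^*+Y_0,\qquad Y^\flat=Y_-e^*+Y_0 .
\]
For a real solution and real $t$ we have $Y_-(t,x)=\overline{Y_+(t,\bar x)}$. Put $D=\pp_t+c\,\pp_x$. Differentiating \eqref{sys} gives
\begin{equation}\label{Y}
DY_+=F_+,\qquad \pp_tY_0+A_0\pp_xY_0=F_0 .
\end{equation}
Here $F_+,F_0$ are components of a polynomial $F$ of degree two in $Y$. Its coefficients are holomorphic in $(t,x,V)$, and it vanishes when $V=Y=0$. Its quadratic part is
\[
-S(D_VA\cdot V_x)V_x-(D_VS\cdot AV_x)V_x+SAS^{-1}(D_VS\cdot V_x)V_x .
\]
When $V_x=S^{-1}e$, the $e$-components of the last two terms cancel. That of the first is $-g$, where $g=D_Vc\cdot S^{-1}e$ and $g(0)=1$. From now on, $x$-derivatives of coefficients are total derivatives along the solution. Then
\begin{equation}\label{f}
F_+=-gY_+^2+f_1Y_++f_2,\qquad c_x=gY_++f_3 .
\end{equation}
The functions $f_j$ depend only on $(t,x,V,Y^\flat)$. Both $f_1$ and $f_3$ are affine in $Y^\flat$, while $f_2$ has degree two in $Y^\flat$ and vanishes when $V=Y^\flat=0$.

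Let $0<\ep\le\de$ be small parameters. Where $Y_+\neq0$ we set
\[
q=-1/Y_+,\qquad \ka=i\ep^2qq_x,\qquad E=-f_1q+f_2q^2 .
\]
From \eqref{Y}, \eqref{f} and $Dq_x=(Dq)_x-c_xq_x$ we obtain
\begin{equation}\label{q}
Dq=-g+E,\qquad D\ka=i\ep^2\,(Eq_x-f_3qq_x-qg_x+qE_x).
\end{equation}
The two terms $\pm gq_x$, which would be the most singular ones, have cancelled in the second equation.

\subsection*{The domain and the data}
Let $\ga(t)=b(t)-ih(t)$ be a curve with $h>0$ and $\ga(0)=-i\de$. For real $t$ and complex $x$, put $\xi=\re x-b$ and
\begin{gather*}
d_\pm=h+h^{1/2}|\xi|\pm\im x,\qquad d_0=\de^{1/2}-2Mt-|\re x|,\qquad d=\min(d_+,d_-,d_0),\\
\rho_+=|x-\ga|+\ep^2h^2,\qquad\rho_-=|x-\bar\ga|+\ep^2h^2,\qquad\rho=\min(\rho_+,\rho_-),\\
\Omega_t=\{x:d\ge0\},\qquad J_t=\{x\in\Omega_t:|x-\ga|\le h\},\qquad\zeta=\tfrac14\ep^2h^2-2i(x-\ga).
\end{gather*}
The set $\Omega_t$ is a bow tie with reentrant vertices at $\ga$ and $\bar\ga$. Its lower half is star-shaped about $\ga$, and $d_\pm\le2\rho_\pm$. On $J_t$ we have $\im(x-\ga)\ge-h^{1/2}|\xi|$, and hence
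\begin{equation}\label{zeta}
\rho=\rho_+\approx|\zeta|,\qquad|\arg\zeta|\le\pi/2+h^{1/2}.
\end{equation}
Let $\mathcal K=\Omega_0\cup\{\de^{1/2}/4\le|\re x|\le\pi,\ |\im x|\le\de^{1/2}\}$. Given $K_0$, we call a real periodic function $V_0$, holomorphic near $\mathcal K$, \emph{admissible} if the following conditions hold at $t=0$.
\begin{itemize}
\item[(D1)] $|V_0|<K_0\ep$ on $\mathcal K$.
\item[(D2)] On $\Omega_0$,
\begin{gather*}
|Y_+|+\rho|\pp_xY_+|<K_0\ep(\rho_+^{-1/2}+\rho^{-1/4}),\\
|Y_0|+\rho|\pp_xY_0|+\rho^2|\pp_x^2Y_0|<K_0\ep\rho^{-1/4}.
\end{gather*}
\item[(D3)] On $J_0$ we have $Y_+\neq0$ and $|\ka-1|<\de^{1/3}$. The number $\nu=q(0,-i\de)/\de$ satisfies $|\nu-\frac12|<\de^{1/3}$.
\end{itemize}
These are strict inequalities between continuous functions on compact sets. So admissibility is an open condition for uniform convergence on any fixed neighborhood of $\mathcal K$.

To produce admissible functions, let $x_b=-i(\de+\ep^2\de^2/8)$ and
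\[
\fy(x)=i\sqrt2\,\Big(1-\sqrt{1-e^{i(x-x_b)}}\Big),\qquad\fy^*(x)=\overline{\fy(\bar x)} .
\]
All square roots are principal. The function $\fy$ has zero mean on $\Tb$, and it is holomorphic off the cuts $x_b-i[0,\infty)+2\pi\mathbb Z$.

\begin{lemma}\label{data}
Let $\Xi(x,\alpha,\beta)\in X$ be periodic in $x$, and holomorphic and bounded by $C_0$ for $|\im x|,|\alpha|,|\beta|<r_1$. Assume that
\[
\Xi(x,0,0)=0,\qquad\Xi(x,\alpha,\beta)^*=\Xi(\bar x,\bar\beta,\bar\alpha),\qquad\pp_\alpha\Xi(x_b,0,0)=S(0,x_b,0)^{-1}e .
\]
Then $V_0=\Xi(x,\ep\fy,\ep\fy^*)$ is admissible if $K_0$ is large and $\de$ is small, both depending only on $A,C_0,r_1$.
\end{lemma}

\begin{proof}
Condition (D1) is clear. A point $x\in\Omega_0$ is at distance $\gtrsim\rho$ from the cuts of $\fy$ and $\fy^*$, and $|x-x_b|\approx\rho_+$. On a disc about $x$ whose radius is a small fixed multiple of $\rho$, we have $|\fy'|\lesssim\rho_+^{-1/2}$ and $S\pp_\alpha\Xi=e+O(\rho_++\ep)$, together with the conjugate statements, and $\pp_x\Xi=O(\ep)$. Since $\rho\ge\ep^2\de^2\ge\ep^4$, on this disc
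\[
|Y-\ep\fy'e-\ep(\fy^*)'e^*|\lesssim\ep+\ep^2\rho^{-1/2}\lesssim\ep\rho^{-1/4}.
\]
Cauchy's inequalities give (D2). If $x\in J_0$, then on the same disc $\zeta=-2i(x-x_b)$ and $\fy'=-(1+O(\de))\zeta^{-1/2}$. The first inequality above now gives $\ep q=(1+O(\de^{1/2}))\zeta^{1/2}$. Since $\ka=\frac i2(\ep^2q^2)_x$, Cauchy's inequality gives (D3).
\end{proof}

\subsection*{A priori estimates}
Fix $K_0$ and an admissible $V_0$, and let $K$ be a large constant to be chosen. We say that $(V,\ga)$ is \emph{controlled} on $[0,t_1]$ if $\ga$ is $C^1$ with $h>0$, if $V$ is a real solution of \eqref{sys} with initial value $V_0$, holomorphic in a neighborhood in $\C^2$ of $\{0\le t\le t_1,\ x\in\Omega_t\}$, and if
\begin{gather}
q(t,\ga(t))=\nu h(t),\label{tip}\\
|\ga'-i|\le\de^{1/4},\label{B1}\\
|V|\le K\ep,\qquad|Y|+\rho|Y_x|\le K\ep\rho^{-1/2}\qquad\text{on }\Omega_t,\label{B2}\\
Y_+\ne0,\qquad|\ka-1|\le\de^{1/4},\qquad|Y^\flat|+\rho|Y^\flat_x|\le\ep^{1/3}h^{-1/2}\qquad\text{on }J_t.\label{B3}
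\end{gather}
The constants $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $A,B,K_0$. Constants $C_K$ may also depend on $K$. The symbol $o(1)$ denotes a quantity that tends to zero with $\de$ for fixed $K$, uniformly in $\ep$, $V_0$, $t$ and $x$.

\begin{lemma}\label{boot}
If $K$ is large and then $\de$ is small, every controlled pair satisfies the inequalities \eqref{B1}--\eqref{B3} with their right sides halved. Moreover, $|Y_+|\approx\ep\rho^{-1/2}$ on $J_t$ and $|Y_0|\lesssim\ep\rho^{-1/4}$ on $\Omega_t$.
\end{lemma}

\begin{proof}
By \eqref{B1}, $t_1\le2\de$, $h\le\de$, $|b|\le\de$, and $|\im x|\le3\de$ on $\Omega_t$. Thus $c,g,S,A_0$ differ from their values at $0$ by at most $C_K\de^{1/2}$. By \eqref{B2} and the form of $F$,
\begin{equation}\label{F}
|F|+\rho|F_x|+\rho\,(|c_x|+|\pp_xA_0|)\,|Y_x|\le C_K\ep\rho^{-1}\qquad\text{on }\Omega_t .
\end{equation}
We shall also use the elementary bound
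\begin{equation}\label{int}
\int_0^{2\de}(\rho+s)^{-j-1}ds\lesssim\de^{1/4}\rho^{-j-1/4},\qquad j=0,1 .
\end{equation}

\emph{Step 1: the solution near the vertex.}
We integrate $(\ep^2q^2)_x=-2i\ka$ along the segment from $\ga$ to $x\in J_t$. By \eqref{tip}, \eqref{B3} and \eqref{zeta}, this gives $\ep^2q^2=(1+o(1))\zeta$. The sign of the root is fixed at $\ga$ by \eqref{tip}. Hence, on $J_t$,
\begin{equation}\label{inner}
\ep q=(1+o(1))\zeta^{1/2},\qquad\rho|q_x|\approx|q|,\qquad|Y_+|\approx\rho|\pp_xY_+|\approx\ep\rho^{-1/2}.
\end{equation}
By \eqref{B2}, \eqref{B3} and the form of the $f_j$, we have on $J_t$
\begin{gather*}
|f_1|+\rho|\pp_xf_1|+|f_3|=o(1)h^{-1/2},\qquad|f_2|+\rho|\pp_xf_2|\le C_K\ep\rho^{-1/2}h^{-1/2},\\
|g_x|\le C_K(1+\ep\rho^{-1/2}).
\end{gather*}
It follows that $|E|+\rho|E_x|\le C_Kh^{-1/2}|q|$. Since $\ep^2|q|^2\approx\rho$, equation \eqref{q} yields
\begin{equation}\label{Dk}
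|D\ka|\le C_Kh^{-1/2}\qquad\text{on }J_t .
\end{equation}
At $x=\ga$ we have $|E|\le C_Kh^{1/2}$. Differentiating \eqref{tip} gives, at that point,
\begin{equation}\label{speed}
\ga'-c=(\nu h'+g-E)\,\frac{i\ep^2\nu h}{\ka}=(1+o(1))\,\frac{i\ep^2h}4 .
\end{equation}
This improves \eqref{B1}.

\emph{Step 2: all characteristics leave the domain.}
Along a $C^1$ curve in the $x$-plane with velocity $\la$, the derivative of $d_+$ is almost everywhere at most
\[
\Phi(\la)=\im(\la-\ga')+h^{1/2}|\la-\ga'|-\tfrac14h^{-1/2}|\xi| .
\]
The symmetric bound holds for $d_-$. So if $\la\in\Lambda$, each of $d_+,d_-,d_0$ decreases at rate at least $\mu$. Since $\rho\ge d/2$ and $\rho$ is Lipschitz, we get, for $x\in\Omega_t$, $\la\in\Lambda$ and $0\le s\le t$,
\begin{equation}\label{cone}
d(t-s,x-\la s)\ge d(t,x)+\mu s,\qquad\rho(t-s,x-\la s)\gtrsim\rho(t,x)+s .
\end{equation}
The speed $c$ is more delicate, because it is close to $\ga'$. We claim that
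\begin{equation}\label{out}
\Phi(c)\le-C^{-1}\ep^2h\qquad\text{at all }x\in\Omega_t\text{ with }d_+=0 .
\end{equation}
At such a point $x-\ga=\xi-ih^{1/2}|\xi|$. Suppose first that $|x-\ga|\ge h$. Integrating $|c_x|\le C_K(1+\ep\rho^{-1/2})$ from $\ga$ to $x$ and using \eqref{speed}, we find
\[
|c-\ga'|\le C_K(|\xi|+\ep|\xi|^{1/2}+\ep^2h)=o(1)h^{-1/2}|\xi| ,
\]
which gives \eqref{out}. Suppose next that $x\in J_t$. By \eqref{f} and Step 1,
\[
c_x=-(1+o(1))\ep\zeta^{-1/2}+o(1)h^{-1/2}\qquad\text{on }J_t .
\]
A primitive of $\zeta^{-1/2}$ is $i\zeta^{1/2}$. Integrating from $\ga$ to $x$ and using \eqref{speed}, we get
\[
c-\ga'=-i\ep\big(\zeta^{1/2}-\tfrac14\ep h\big)+o(1)\big(\ep\rho^{1/2}+h^{-1/2}|\xi|\big).
\]
Within the same error we may replace $\zeta$ by $\zeta_0=\frac14\ep^2h^2-2i\xi$. Now
\[
\re\zeta_0^{1/2}\ge\max\big(\tfrac12\ep h,\ |\zeta_0/2|^{1/2}\big),
\]
so $\re\zeta_0^{1/2}-\frac14\ep h\gtrsim\rho^{1/2}$. Therefore $\Phi(c)\le-C^{-1}\ep\rho^{1/2}$, and \eqref{out} follows.

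Let $x(s)$ be the characteristic, $x'=c$, that ends at a point of $\Omega_t$ at time $t$. Along it $d_-$ and $d_0$ decrease at rate at least one. By \eqref{out}, $d_+$ is strictly decreasing near any time at which it vanishes. Hence the characteristic extends back to $s=0$, with $x(s)\in\Omega_s$.

\emph{Step 3: bounds for $V$, $\ka$ and $Y_+$.}
We have $|V_t|\le C_K\ep\rho^{-1/2}$. By \eqref{cone} with $\la=0$, this gives $|V|\le(K_0+o(1))\ep$.

Along a characteristic, $|x'-\ga'|=o(1)$ and $h'=-1+o(1)$, so $|x(s)-\ga(s)|-h(s)$ is increasing. A characteristic that ends in $J_t$ therefore lies in $J_s$ for all $s\le t$. By \eqref{Dk} and (D3),
\[
|\ka-1|\le\de^{1/3}+C_K\de^{1/2}\qquad\text{on }J_t .
\]
Next we show that
\begin{equation}\label{Yplus}
|Y_+|+\rho|\pp_xY_+|\lesssim\ep(\rho_+^{-1/2}+\rho^{-1/4})\qquad\text{on }\Omega_t .
\end{equation}
On $J_t$ this follows from \eqref{inner}. If $x\notin J_t$, follow its characteristic back to the last time $t_0$ at which $x(t_0)\in J_{t_0}$, or to $t_0=0$ if there is no such time. Then
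\[
\tfrac12(t-t_0)\le h(t_0)\le|x(t_0)-\ga(t_0)|\le|x-\ga(t)|+o(1)(t-t_0).
\]
So $t-t_0\le3|x-\ga(t)|$, and $\rho_+(s,x(s))\gtrsim\rho_+(t,x)+t-s$ on $[t_0,t]$. The same inequality holds for $\rho_-$, because $\rho_-$ is Lipschitz and $2\rho_-\ge d_-\ge t-s$ along the characteristic. At time $t_0$, the bound \eqref{Yplus} holds by \eqref{inner} or (D2). We integrate $DY_+=F_+$ and $D\pp_xY_+=\pp_xF_+-c_x\pp_xY_+$ from $t_0$ to $t$. By \eqref{F} and \eqref{int}, the increments are $o(1)\ep\rho^{-1/4}$ and $o(1)\ep\rho^{-5/4}$. This proves \eqref{Yplus}.

\emph{Step 4: bounds for $Y_0$.}
Let $A_*=A_0(0)$. Suppose that $f$ is holomorphic and $f_t+A_*f_x=\tilde f$. By Cauchy's theorem,
\[
\frac{d}{ds}\oint_{\pp\Lambda}(\la-A_*)^{-1}f(t-s,x-\la s)\,d\la=-\oint_{\pp\Lambda}(\la-A_*)^{-1}\tilde f(t-s,x-\la s)\,d\la .
\]
All the points involved lie in the domain, by \eqref{cone}. At $s=0$ the integral on the left is $2\pi if(t,x)$. Therefore
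\begin{equation}\label{duh}
|f(t,x)|\lesssim\sup_{\la\in\Lambda}|f(0,x-\la t)|+\int_0^t\sup_{\la\in\Lambda}|\tilde f(t-s,x-\la s)|\,ds .
\end{equation}
We apply this to $f=\pp_x^jY_0$ and $\tilde f=\pp_x^jG$, where $G=F_0-(A_0-A_*)\pp_xY_0$. Let
\[
\Gamma=\ep^{-1}\sup\big\{d^{1/2}\rho^{7/4}|\pp_x^2Y_0|:\ 0\le t\le t_1,\ x\in\Omega_t\big\},
\]
which is finite by compactness. By \eqref{F},
\[
|G_x|\le C_K\ep\rho^{-2}+o(1)\,\ep\Gamma d^{-1/2}\rho^{-7/4}.
\]
On the disc of radius $d/4$ about an interior point, $d$ and $\rho$ change by at most a factor of two. So $d|G_{xx}|$ obeys a bound of the same form. From \eqref{duh}, \eqref{cone} and (D2) we obtain
\begin{align*}
\ep^{-1}|\pp_x^2Y_0|&\lesssim\rho^{-9/4}+\int_0^t\Big(\frac{C_K}{(d+s)(\rho+s)^2}+\frac{o(1)\Gamma}{(d+s)^{3/2}\rho^{7/4}}\Big)ds\\
&\lesssim\big(1+C_K\de^{1/4}+o(1)\Gamma\big)\,d^{-1/2}\rho^{-7/4}.
\end{align*}
Hence $\Gamma\lesssim1$. We now use \eqref{duh} with $j=1$, together with \eqref{int} and
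\[
\int_0^\infty s^{-1/2}(\rho+s)^{-7/4}ds\lesssim\rho^{-5/4}.
\]
This gives $|\pp_xY_0|\lesssim\ep\rho^{-5/4}$. Then $|G|\le C_K\ep\rho^{-1}+o(1)\ep\rho^{-5/4}$, and the case $j=0$ gives
\begin{equation}\label{Y0}
|Y_0|+\rho|\pp_xY_0|\lesssim\ep\rho^{-1/4}\qquad\text{on }\Omega_t .
\end{equation}

By \eqref{Yplus}, its mirror image for $Y_-$, and \eqref{Y0}, the bounds \eqref{B2} hold with a constant $C$ independent of $K$. We take $K\ge2C$. On $J_t$ we have $\rho_-\ge h$ and $\rho\ge\ep^2h^2$, so the same estimates give $|Y^\flat|+\rho|Y^\flat_x|\lesssim\ep^{1/2}h^{-1/2}$. Together with the bound on $\ka$ from Step 3, this improves \eqref{B3}.
\end{proof}

\subsection*{Continuation and blowup}
The Cauchy--Kovalevskaya theorem holds for \eqref{sys}, since its proof by majorants works in a Banach space. We need a version with the sharp domain of dependence, in the spirit of Zerner's theorem \cite{Ze}.

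\begin{lemma}\label{ext}
Let $\mathbb D=\{|\la-\la_0|\le\ell\}$ contain the spectrum of $A(t_1,x_1,V_1)$ in its interior. Suppose that $V(t_1-s,\cdot)$ is holomorphic and $|V-V_1|\le\beta$ on the disc $x_1-s\mathbb D$. If $s,\beta>0$ are small, then the solution with this initial value is holomorphic near the closed segment from $(t_1-s,x_1-s\la_0)$ to $(t_1,x_1)$.
\end{lemma}

\begin{proof}
We make the system autonomous by adjoining $t$ and $x$ as unknowns with speed $\la_0$. In an equivalent norm, $|A(V_1)-\la_0|\le\ell_1<\ell$. The function
\[
\widetilde V(\tau,y)=V\big(t_1-s+s\tau,\ x_1-s\la_0(1-\tau)+sy\big)-V_1
\]
solves $\widetilde V_\tau=-(A-\la_0)\widetilde V_y+sB$. Its Taylor series is majorized by that of the solution of
\[
W_\tau=\Big(\ell_1+\frac{C_1W}{1-C_1W}\Big)W_y+\frac{sC_1}{1-C_1W},\qquad W(0,y)=\frac{\beta}{1-y/\ell},
\]
with $C_1$ independent of $s$ and $\beta$. Fix $\ell_2\in(\ell_1,\ell)$. On the characteristic issued from $y_0$, with $|y_0|\le\ell_2$, we have $W=O(s+\beta)$ and $y=y_0-\ell_1\tau+O(s+\beta)$ for $|\tau|\le2$. By Rouch\'e's theorem, $y_0$ is a holomorphic function of $(\tau,y)$ on a polydisc $|\tau|<1+\theta$, $|y|<\theta$, with $\theta>0$. Both series converge there.
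\end{proof}

\begin{proposition}\label{red}
Assume (A1)--(A3) and fix $K_0$. Let $0<\ep\le\de$ with $\de$ small, and let $V_0$ be admissible. Then there are $t_*\in(0,2\de]$, $x_*\in\Tb$ and a real-analytic solution of \eqref{sys} on $[0,t_*)\times\Tb$ with initial value $V_0$, such that
\[
\sup|V|=o(1),\qquad\sup\ (t_*-t+|x-x_*|)^{1/2}|V_x|<\infty .
\]
Moreover, there are real points $b(t)\to x_*$, with $|b(t)|\le\de$, at which
\begin{equation}\label{low}
V_x=Y_+e+\overline{Y_+}\,e^*+o(1)|Y_+|,\qquad|Y_+|\approx\ep(t_*-t)^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply the Cauchy--Kovalevskaya theorem on the discs of radius $\de^{1/2}/4$ centered at the real points with $\de^{1/2}/2\le|x|\le\pi$. By (D1) and scaling, it gives a bounded holomorphic solution for $|t|\le C^{-1}\de^{1/2}$ on the discs of half this radius. For $0\le t\le2\de$ this \emph{outer solution} is $o(1)$, by Cauchy's inequality in $t$. It is defined near the sides $d_0=0$ of $\Omega_t$ and near all real points outside $\Omega_t$. By analytic continuation in $t$, it agrees with any controlled solution on the overlap.

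At the vertex, $|q_x|\approx(\ep^2h)^{-1}\gg|\nu|$. So the implicit function theorem solves \eqref{tip}, that is $q(t,\ga)+\nu\im\ga=0$, locally for $\ga$. At $t=0$, conditions (D1)--(D3) give \eqref{B2} and \eqref{B3} with strict inequalities. The first equality in \eqref{speed}, which does not use \eqref{B1}, then gives \eqref{B1} strictly. Thus a controlled pair exists for a short time. By Lemma \ref{boot} and continuity, a pair controlled on a closed interval is controlled on a longer one.

Let $[0,t_*)$ be the maximal interval of control. The curve $\ga$ has a limit at $t_*$. We claim that $h(t_*)=0$. Suppose instead that $h(t_*)>0$. Then $\rho$ is bounded below, so $V$ is uniformly Lipschitz and has a limit $V_1$ at each point $(t_*,x_1)$ with $x_1\in\Omega_{t_*}$. We show that $V$ extends holomorphically near this point. If $d_0=0$ there, we use the outer solution. If $d>0$, we use Lemma \ref{ext}. By symmetry, only the case $d_+=0$ remains.

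Choose $\iota=\pm1$ with $\iota\xi\ge0$ at $(t_*,x_1)$, and let $\tilde d=h+\iota h^{1/2}\xi+\im x$. Then $\tilde d\le d_+$ and $\tilde d(t_*,x_1)=0$. For bounded $\la$,
\[
s^{-1}\tilde d(t_*-s,x_1-s\la)=\alpha_s-\im\la-\iota h(t_*)^{1/2}\re\la+O(s),
\]
where $\alpha_s$ does not depend on $\la$. Along the line $t\mapsto x_1-(t_*-t)\la$, the derivative of $\tilde d$ is at most $\Phi(\la)+O(t_*-t)$. For $\la=c(t_*,x_1,V_1)$, we apply \eqref{out} at the boundary point with the same real part and use the continuity of $c$. For the rest of the spectrum we have $\Phi\le-\mu$. It follows that the displayed quantity is bounded below on the spectrum of $A(t_*,x_1,V_1)$ by a positive constant, for all small $s$.

A compact subset of an open half-plane lies in the interior of a closed disc contained in that half-plane. So there is a disc $\mathbb D$, with the spectrum in its interior, such that $x_1-s\mathbb D\subset\Omega_{t_*-s}$ for all small $s$. Lemma \ref{ext} now gives the extension. These local extensions agree with $V$, and hence with each other, by the identity theorem. The bounds pass to $t=t_*$ by continuity, and $\ga$ is $C^1$ there by the implicit function theorem. So the pair is controlled on $[0,t_*]$, which contradicts maximality.

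Thus $h(t_*)=0$. Put $x_*=b(t_*)$. By \eqref{B1}, $h\approx t_*-t$, and $\rho\approx t_*-t+|x-x_*|$ for real $x\in\Omega_t$. The upper bounds follow from \eqref{B2} and the outer solution. Finally, $b(t)\in J_t$ and $\rho\approx h$ at that point, so Lemma \ref{boot} gives \eqref{low}.
\end{proof}

\section{Blowup for open sets of data in the primitive equations}\label{S-4}

We now apply Proposition \ref{red} to \eqref{PE2}. When $R=0$ and $v=T=0$, this is the system studied in \cite{CINT}:
\begin{equation}\label{HE}
u_t+uu_x+wu_z+p_x=0,\qquad p_z=0,\qquad u_x+w_z=0,\qquad w|_{z=0,1}=0 .
\end{equation}
For \eqref{HE} we want a conclusion about all classical solutions, so we begin with a uniqueness statement. Its proof combines an indefinite version of the weighted vorticity energy of \cite{MW} with a Carleman estimate of Calder\'on \cite{Ca}.

\begin{proposition}\label{uniq}
There is $\theta_0>0$ with the following property. Let $u$ be a smooth periodic solution of \eqref{HE} on $[0,t_1]$ such that
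\[
\sup_{t,x}\|u(t,x,\cdot)-\alpha-U_*\|_{C^3([0,1])}\le\theta_0
\]
for some constant $\alpha$. Then every solution $\tilde u\in C^2([0,t_1]\times\Tb\times[0,1])$ with the same initial value equals $u$.
\end{proposition}

\begin{proof}
By \eqref{gal} we may take $\alpha=0$. We have $-U_*/U_*''=(3U_*^2+1)^3/96>0$. So for small $\theta_0$, the function $u_{zz}(t,x,\cdot)$ has a single zero, which is simple. Let $u_s(t,x)$ be the value of $u$ there. The weight $G=-(u-u_s)/u_{zz}$ is smooth and uniformly close to $-U_*/U_*''$.

For $\om\in L^2(0,1)$, define $\psi$ by $\psi_{zz}=\om$ and $\psi(0)=\psi(1)=0$. At each $(t,x)$, the operator $\mathcal M\om=u\om-u_{zz}\psi$ is symmetric for the bilinear form
\[
\mathcal Q(\om_1,\om_2)=\av{G\om_1\om_2-\psi_{1,z}\psi_{2,z}}=\av{(G\om_1+\psi_1)\om_2}.
\]
By Lemma \ref{generic}(i), $\av{(u-\la)^{-2}}$ has a simple nonreal zero $c(t,x)$, which is smooth in $(t,x)$. Let $\psi_c=(u-c)\int_0^z(u-c)^{-2}dz'$ and $\om_c=\pp_z^2\psi_c$. Then $\mathcal M\om_c=c\,\om_c$. We claim that, for real $\om$,
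\begin{equation}\label{coer}
\av{\om^2}\le C\,\mathcal Q(\om,\om)+C^2|\mathcal Q(\om_c,\om)|^2 .
\end{equation}

By continuity it suffices to prove this for $u=U_*$. Let $\mu_1<\mu_2<\cdots$ be the Dirichlet eigenvalues of $-G\pp_z^2$. In the eigenfunction basis, $\mathcal Q$ is diagonal with entries $\mu_n(\mu_n-1)$. The function $U_*$ solves $-GU_*''=U_*$ and vanishes only at $z=1/2$. Sturm's comparison theorem therefore gives $\mu_2>1$, so $\mathcal Q$ is positive definite on a hyperplane.

Since $c\ne\bar c$, we have $\mathcal Q(\om_c,\overline{\om_c})=0$. So $\mathcal Q$ has zero trace in the basis $\re\om_c,\im\om_c$ of the plane that they span. This plane meets the hyperplane, so it contains a positive vector, and hence also a negative one. As $\mathcal Q$ cannot be nonpositive on a plane, it is positive on the nonzero vectors with $\mathcal Q(\om_c,\om)=0$. Since $\mathcal Q$ is a coercive form minus a compact one, \eqref{coer} follows by weak compactness.

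Now let $\om=\tilde u_z-u_z$, and let $\|\cdot\|$ be the spatial $L^2$ norm. Constants may depend on both solutions. The means $\av u$ and $\av{\tilde u}$ are the same constant, so $\tilde u-u=\psi_z$ and $\tilde w-w=-\psi_x$. Hence
\begin{equation}\label{diff}
\om_t+u\om_x-u_{zz}\psi_x+\tilde w\om_z=-\tilde u_{xz}\psi_z .
\end{equation}
Integrating by parts, we find, up to errors $O(\|\om\|^2)$,
\[
\frac d{dt}\iint G\om^2=-2\iint(u-u_s)\om\psi_x,\qquad\frac d{dt}\iint\psi_z^2=-2\iint u\om\psi_x .
\]
The difference of the right sides is $\iint(\pp_xu_s)\psi_z^2$. Thus $\frac d{dt}\int_\Tb\mathcal Q(\om,\om)\,dx\lesssim\|\om\|^2$. Let $f(t,x)=\mathcal Q(\om_c,\om)$. Then
\begin{equation}\label{two}
\|\om(t)\|^2\lesssim\|f(t)\|^2+\int_0^t\|f\|^2ds,\qquad\|f_t+cf_x\|\lesssim\|\om\| .
\end{equation}
The first bound follows from \eqref{coer} and Gronwall's inequality. The second follows from \eqref{diff}, the symmetry of $\mathcal M$, and an integration by parts in $z$.

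For small $t_0$, large $\tau$, and $k\in C^1([0,t_0]\times\Tb)$ vanishing at $t=0$ and $t=t_0$, Calder\'on's estimate reads
\begin{equation}\label{carl}
\tau\int_0^{t_0}e^{\tau(t-t_0)^2}\|k\|^2dt\lesssim\int_0^{t_0}e^{\tau(t-t_0)^2}\|k_t+ck_x\|^2dt .
\end{equation}
We recall the reason. Write $c=c_1+ic_2$. After conjugation by $e^{\tau(t-t_0)^2/2}$, the operator is, up to a bounded term, the sum of
\[
L_1=\pp_t+c_1\pp_x+\tfrac12\pp_xc_1\quad\text{and}\quad L_2=i\big(c_2\pp_x+\tfrac12\pp_xc_2\big)-\tau(t-t_0),
\]
which are skew-symmetric and symmetric. The commutator $[L_2,L_1]$ is $\tau$ plus a fixed first-order operator in $x$. Since $c_2\ne0$, we can express $\pp_x$ through $L_2$. In the space-time $L^2$ norm this gives
\[
\|(L_1+L_2)k\|^2\ge\|L_2k\|^2+\tau\|k\|^2-C\|L_2k\|\|k\|-C(1+\tau t_0)\|k\|^2\ge\tfrac\tau2\|k\|^2 .
\]

We apply \eqref{carl} to $f$ times a cutoff in time that equals one on $[0,t_0/2]$. The weight is decreasing, so \eqref{two} gives
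\[
(\tau-C)\int_0^{t_0/2}e^{\tau(t-t_0)^2}\|f\|^2dt\le Ce^{\tau t_0^2/4}.
\]
Letting $\tau\to\infty$ shows that $f$, and hence $\om$, vanishes on $[0,t_0/2]$. The upper bound required of $t_0$ depends only on $c$, so we can iterate.
\end{proof}

\begin{theorem}\label{main}
Let $R\in\R$, and let $(u^0,v^0,0)$ be a smooth datum such that, for some $x_0$, the profile $u^0(x_0,\cdot)$ is constant or unstable. Let $\sigma,\theta>0$ and $m\in\mathbb N$. Then there is a nonempty open set $\mathcal U\subset\mathcal A_\sigma$, within distance $\theta$ of $(u^0,v^0,0)$ in $C^m$, with the following property.

For every datum in $\mathcal U$ there are $t_*\in(0,\theta)$, $x_*\in\Tb$ and $C>0$ such that \eqref{PE2} has a unique real-analytic solution on $[0,t_*)\times\Tb\times[0,1]$, and:
\begin{itemize}
\item[(i)] $u$, $v$, $T$ and each of their $z$-derivatives are bounded;
\item[(ii)] $|u_x|+|v_x|+|T_x|+|w|\le C(t_*-t+|x-x_*|)^{-1/2}$;
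\item[(iii)] $\|u_x(t)\|_{L^\infty}\ge\|w(t)\|_{L^\infty}\ge C^{-1}(t_*-t)^{-1/2}$ for $t$ close to $t_*$.
\end{itemize}
The set $\mathcal U$ contains data with $T_0=0$. If $v^0=0$, it contains data with $v_0=T_0=0$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to section \ref{S-3}.}
A constant profile becomes unstable when we add a small nonzero multiple of $U_*$. By Hurwitz's theorem, instability persists under uniformly small perturbations. By approximation, Lemma \ref{generic}(ii), \eqref{gal} and a translation, we may therefore assume that $u^0,v^0$ are real-analytic with zero means, that $x_0=0$, and that $U=u^0(0,\cdot)$ is nondegenerate. Let $c$ be the highest zero of $I_2$. Choose $r<\sigma/3$ so that $u^0,v^0$ are bounded and holomorphic on $\{|\im x|<3r\}\times O_{3r}$, and $|\im U|<\frac12\im c$ on $O_{3r}$.

Let $\mathbf V^0(t,x)$ be the Cauchy--Kovalevskaya solution of \eqref{SLX} with initial value $(1,u^0,v^0,0)$. The difference $V=\mathbf V-\mathbf V^0$ solves a system \eqref{sys} with $A=\mathbf A(\mathbf V^0+V)$ and $B(t,x,0)=0$. We pass to the variables $(t\im c,\,x-t\re c)$, which does not change the initial data. By Lemma \ref{spec}, assumptions (A1)--(A3) then hold, with
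\[
e=n_0\big((U-c)^{-2},-(U-c)^{-1},0,0\big)\qquad\text{for some }n_0\in\C\setminus\{0\}.
\]

\emph{Step 2: one admissible datum.}
Put $U_b=u^0(x_b,\cdot)$. By Lemma \ref{spec},
\[
S(0,x_b,0)^{-1}e=n_b\big((U_b-c_b)^{-2},-(U_b-c_b)^{-1},0,0\big),\qquad\av{(U_b-c_b)^{-2}}=0,
\]
where $n_b\to n_0$ and $c_b\to c$ as $\de\to0$. Define
\[
\Theta(a)=n_b\int_0^a(U_b-c_b)^{-2}da',\qquad\chi_1=-\big((U_b-c_b)\Theta\big)',\qquad\chi_2=-v^0_z(x_b,\cdot)\Theta .
\]
These functions are holomorphic and uniformly bounded on $O_{2r}$. Moreover $\Theta(0)=\Theta(1)=0$ and $\av{\chi_1}=0$. For small $\alpha,\beta\in\C$, let
\begin{gather*}
Z_0=a+\alpha\Theta+\beta\Theta^*,\qquad u^1=u^0+\alpha\chi_1+\beta\chi_1^*,\qquad v^1=v^0+\alpha\chi_2+\beta\chi_2^*,\\
\Xi(x,\alpha,\beta)=\big(\pp_aZ_0,\ u^1(x,Z_0),\ v^1(x,Z_0),\ 0\big)-\mathbf V^0(0,x).
\end{gather*}
Then $\pp_\alpha\Xi(x_b,0,0)=(\Theta',\chi_1+U_b'\Theta,0,0)=S(0,x_b,0)^{-1}e$. So Lemma \ref{data} applies, with $C_0$ and $r_1$ independent of $\de$ and $\ep$.

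From now on we put $\alpha=\ep\fy(x)$ and $\beta=\ep\fy^*(x)$. Then $(u^1,v^1,0)$ is a datum with zero means, and $Z_0(x,\cdot)$ is a diffeomorphism of $[0,1]$ for real $x$. We first fix $\de$ small, with $\de^{1/2}<r$ and $2\de<\theta\im c$. We then fix $\ep\le\de$ so small that this datum is within $\theta/2$ of $(u^0,v^0,0)$ in $C^m$.

\emph{Step 3: the open set.}
We keep the initial foliation $Z_0$ fixed. Given a datum in $\mathcal A_\sigma$, we subtract the means of $u_0$ and $v_0$ and form
\[
V_0=\big(\pp_aZ_0,\ u_0(x,Z_0),\ v_0(x,Z_0),\ T_0(x,Z_0)\big)-\mathbf V^0(0,x).
\]
This is a continuous affine map from $\mathcal A_\sigma$ to the bounded holomorphic $X$-valued functions on a small fixed neighborhood of $\mathcal K$. Let $\mathcal U$ be the set of data for which $V_0$ is admissible and whose $C^m$ distance to $(u^0,v^0,0)$ is less than $\theta$. It is open.

To see that it is nonempty, note that $\fy$ is a holomorphic function of $e^{ix}$ in the plane minus a ray. By Runge's theorem, it is a locally uniform limit of polynomials in $e^{ix}$ there. Likewise $\chi_1,\chi_2,u^0,v^0$ are locally uniform limits of polynomials in $z$ and $e^{\pm ix}$. Hence $u^1$ and $v^1$ are limits of real polynomials in $z$, $\cos x$ and $\sin x$, uniformly on a neighborhood of $\mathcal K$ times compact subsets of $O_{2r}$. We subtract from each approximation of $u^1$ its vertical mean, which tends to zero. The resulting data belong to $\mathcal A_\sigma$, and eventually to $\mathcal U$. They have $T_0=0$, and we can take $v_0=0$ if $v^0=0$.

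\emph{Step 4: blowup.}
For a datum in $\mathcal U$, Proposition \ref{red} gives a solution of \eqref{SL} with $\eta=1+o(1)$. The constraints of Lemma \ref{back} hold at $t=0$, by the substitution $z=Z_0(x,a)$. Lemma \ref{back} and \eqref{gal} then give the analytic solution of \eqref{PE2}. The bound on $V$ in $X$ gives (i). The bound on $V_x$, the chain rule and \eqref{w} give (ii), since all our changes of frame are Lipschitz in time.

For (iii), we insert \eqref{low} in \eqref{w}. At the points $b(t)$ we have $(\eta,\hat u)=(1,U)+o(1)$, and $\mathbf V^0_x$ is bounded. Therefore
\[
w=2\re(n_0Y_+\psi_c)+o(1)|Y_+|+O(1),\qquad\psi_c(a)=(U(a)-c)\int_0^a(U-c)^{-2}da' .
\]
The function $\psi_c$ is nonzero, vanishes at $0$ and $1$, and solves $(U-c)\psi_c''=U''\psi_c$. Every real solution of this equation is affine, as its imaginary part shows. So no nonzero complex multiple of $\psi_c$ is real, and $\sup_a|\re(n_0Y_+\psi_c)|\gtrsim|Y_+|$ with a constant independent of $\de$. For small $\de$, this and \eqref{low} give the lower bound on $w$. Finally $|w|\le\|u_x\|_{L^\infty}$, because $w=-\int_0^zu_x\,dz'$.
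\end{proof}

\begin{theorem}\label{smooth}
Let $\sigma,\theta>0$ and $m\ge1$. There is a nonempty open subset of $\{u_0:(u_0,0,0)\in\mathcal A_\sigma\}$, consisting of data with $\|u_0-U_*\|_{C^m}<\theta$ and $\pp_zu_0>0$, with the following property. For each of these data, \eqref{HE} has a real-analytic solution on an interval $[0,t_*)$, with $t_*<\theta$, that satisfies (i)--(iii). Every $C^2$ solution with the same datum coincides with it. In particular, no $C^2$ solution exists on $[0,t_*]$.
\end{theorem}

\begin{proof}
Since $U_*'\ge1$, we may decrease $\theta$ so that $\pp_zu_0>0$. We apply the proof of Theorem \ref{main} with $R=0$ and $(u^0,v^0)=(U_*,0)$, and intersect $\mathcal U$ with $\{v_0=T_0=0\}$. Then $v$ and $T$ remain zero. By Lemma \ref{generic}(i), no preliminary perturbation is needed in Step 1, and $\mathbf V^0=(1,U_*,0,0)$ is constant. Since $V=o(1)$ in $X$, the hypothesis of Proposition \ref{uniq} holds on every interval $[0,t_1]$ with $t_1<t_*$, once $\de$ is small. That proposition and (iii) complete the proof.
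\end{proof}

\begin{remark}
By (i) and (ii), the functions $u,v,T$ stay bounded in $C^{1/2}$, and the integral $\int_0^{t_*}\|\nabla(u,v,T)\|_{L^\infty}dt$ is finite. So the finiteness of this integral is not a continuation criterion for analytic solutions of the inviscid primitive equations.
\end{remark}

\begin{remark}
Our solutions solve the three-dimensional system \eqref{PE}, but we prove stability only for perturbations that are independent of $y$ and small in an analytic norm. We do not claim openness in $C^m$. The question of blowup from strictly convex profiles is not addressed here.
\end{remark}

\end{document}
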